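\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\mS}{{\mathbb S}^2}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mE}{{\mathbb E}}
\newcommand{\cH}{{\mathcal H}^1}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\w}{\omega}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{Dynamics and the Burnside Problem for Diffeomorphisms of the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group of $C^\infty$-diffeomorphisms of the two-sphere is finite if each of its elements has finite order. No invariant measure is assumed, and no bound on the orders. This answers the Burnside question of Ghys and Farb for smooth actions on the sphere. We first show that, in the absence of hyperbolic fixed points, the sphere carries geodesic metrics which the generators expand arbitrarily little on average. We then study a limit of these metrics. In the limit, the translates of a suitable curve give a stationary family of rectifiable curves, any two of which intersect. Plane topology and the martingale convergence theorem show that an infinite periodic group has no such family.
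\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec-intro}

A group is \emph{periodic} if all of its elements have finite order, and has \emph{bounded exponent} if these orders are bounded. Burnside asked in 1902 whether a finitely generated periodic group must be finite. Schur \cite{Schur} proved this for subgroups of $GL(n,{\mathbb C})$. For abstract groups it is false, by the work of Golod \cite{Golod}, and it remains false for bounded exponent, by the work of Novikov and Adian \cite{NA}.

Ghys and Farb asked whether Schur's theorem extends to groups of homeomorphisms, or of diffeomorphisms, of a compact manifold; see \cite{Fisher,HKR}. For the circle the answer is yes, by H\"older's theorem. Rebelo and Silva \cite{RS} treated symplectic actions on certain $4$-manifolds. Guelman and Liousse \cite{GL2} gave a positive answer for compact orientable surfaces other than the sphere and the torus, and for measure-preserving actions on the torus \cite{GL1}. Seo \cite{Seo} extended the first of these results to non-orientable surfaces other than the projective plane and the Klein bottle.

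These results on surfaces rely on the fundamental group or on the boundary, and the sphere has needed other methods. Guelman and Liousse \cite{GL2} proved finiteness for $C^1$-actions on $\mS$ with a finite orbit. Conejeros \cite{Conejeros} proved it for $2$-groups of bounded exponent; see also Chen \cite{Chen}. The closest earlier result is that of Hurtado, Kocsard and Rodr\'iguez Hertz \cite{HKR}: a finitely generated group of $C^\infty$-diffeomorphisms of $\mS$ is finite if it preserves an area form and has bounded exponent. We remove both hypotheses.

\begin{thm}\label{thm-main}
Every finitely generated periodic group of $C^\infty$-diffeomorphisms of $\mS$ is finite.
\end{thm}

Lifting to the double cover gives:

\begin{cor}
Every finitely generated periodic group of $C^\infty$-diffeomorphisms of the real projective plane is finite.
\end{cor}

The proof starts from the dichotomy used by Hurder and Langevin \cite{HL} for codimension-one foliations. If transverse derivatives grow exponentially with word length, they obtain hyperbolic fixed points. Where the maximal derivative $\mu_n(x)$ of words of length $n$ grows subexponentially, the series $\sum e^{-\e n}\mu_n(x)$ converges, and it defines a transverse metric which is almost invariant. A similar dichotomy is used in \cite{HKR}, where preservation of area turns one non-zero Lyapunov exponent into a saddle.

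Without an area form, this dichotomy fails on a surface. The exponents may be $0$ and $-\lambda$, and then derivatives grow exponentially while no closing lemma applies. We therefore replace the \emph{maximum} over words by the \emph{mean} over words, and derivatives at a point by lengths of curves. This leads to the following notion.

\begin{defn}\label{def-tempered}
Let $G$ be a group of homeomorphisms of $\mS$ with finite symmetric generating set $S$. We say that $G$ \emph{admits tempered metrics} if for each $\e>0$ there is a geodesic metric $d$ on $\mS$, inducing the usual topology, such that
\begin{equation}\label{eq-tempered}
\frac{1}{|S|}\sum_{s\in S} d(sx,sy)\ \le\ e^{\e}\, d(x,y)\qquad\text{for all } x,y\in\mS .
\end{equation}
\end{defn}

\begin{thm}\label{thm-metrics}
A finitely generated group of orientation-preserving $C^\infty$-diffeomorphisms of $\mS$, no element of which has a hyperbolic fixed point, admits tempered metrics.
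\end{thm}

\begin{thm}\label{thm-top}
Let $G$ be a finitely generated periodic group of orientation-preserving homeomorphisms of $\mS$ with no common fixed point. If $G$ admits tempered metrics, then $G$ is finite.
\end{thm}

These two results imply Theorem~\ref{thm-main}. Indeed, we may pass to the orientation-preserving subgroup. If it has a common fixed point, it is finite by \cite[Theorem~1]{GL2}. Otherwise both theorems apply, as a map of finite order has no hyperbolic fixed point.

Theorem~\ref{thm-metrics} is deduced in Section~\ref{sec-tempered} from theorems of Katok and Yomdin. This is the only place where class $C^\infty$ is needed. Most of the paper concerns Theorem~\ref{thm-top}. The difficulty is that \eqref{eq-tempered} does not make the generators almost isometric, and the metrics need not lie in a compact family.

We normalize the metrics by the length of a shortest curve which meets all of its translates, and let $\e\to0$ along an ultrafilter. This gives an action on a geodesic space $X$, in which lengths are supermartingales along random words. Suppose that $G$ is infinite. In Section~\ref{sec-orbits} we show that $X$ contains no finite orbit, and no minimal compact set which is equicontinuous or has finite length in a suitable sense. In Section~\ref{sec-curves} we construct a stationary random curve in $X$ such that two independent copies always intersect. The curve splits into a rigid part and countably many arcs, and on each of these arcs a random word has a single repelling point. In Section~\ref{sec-intersections} we exclude the three possible kinds of intersection, which is the desired contradiction.

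Several ingredients have antecedents. Lengths which are martingales were used for actions on the line by Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}, and repelling points of random words on the circle go back to Antonov \cite{Antonov}. The limit measures in Section~\ref{sec-curves} are those of Furstenberg \cite{Furstenberg}. The big faces of Section~\ref{sec-basics} are analogous to the tangles of Robertson and Seymour \cite{RSey}. Lemma~\ref{lem-triangle} is in the spirit of Moore's triod theorem \cite{Moore}, and Lemma~\ref{lem-saddle} uses an isolating neighborhood in the sense of Conley \cite{Conley}.

\section{Sphere Basics}\label{sec-basics}

This section collects the facts from plane topology and probability used later. Throughout it, $G$ is a periodic group of orientation-preserving homeomorphisms of $\mS$, with a finite symmetric generating set $S$.

\subsection{Faces and fixed points}

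A \emph{face} of a continuum $\G\subset\mS$ is a component of its complement. A face $F$ is an open disc, and its complement $F^c$ is a continuum. The following remark is used several times.

\begin{lemma}\label{lem-faces}
Let $F$ be a face of $\G$ and $F'$ a face of $\G'$, with $\G'\subset F$ and $\G\subset F'$. Then $F^c$ and $(F')^c$ are disjoint.
\end{lemma}
\proof
The set $F^c$ is connected, misses $\G'$ and contains $\G$. So it lies in $F'$.
\endproof

By the theorem of Ker\'ekj\'art\'o \cite{CK}, a periodic orientation-preserving homeomorphism of the sphere, or of an open disc, is conjugate to a rotation. This gives:

\begin{lemma}\label{lem-poles}
An element $g\ne1$ of $G$ has exactly two fixed points. If $F$ is a $g$-invariant face of a continuum, then one of them lies in $F$ and the other in $F^c$.
\end{lemma}

Periodicity will mostly be used in the following form. For any action of $G$, any $g\in G$ and any subset $C$,
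\begin{equation}\label{eq-notrap}
gC\subset C\ \Longrightarrow\ gC=C .
\end{equation}

If neither of two paths $\alpha,\beta$ passes through an endpoint of the other, then $\alpha\cdot\beta$ denotes their intersection number modulo $2$. It vanishes when $\alpha$ is a loop and the ends of $\beta$ lie in one face of $\alpha$. We also recall van Kampen's theorem \cite{vK}: in a general position drawing of $K_{3,3}$ on $\mS$, the total number of crossings between non-adjacent edges is odd.

\subsection{Big faces and linked continua}

\begin{defn}
An open set $U\subset\mS$ is \emph{big} if $g(U^c)\subset U$ for some $g\in G$. A continuum $\G$ is \emph{linked} if $g\G\cap\G\ne\emptyset$ for all $g\in G$.
\end{defn}

\begin{lemma}\label{lem-big}
Any two big sets intersect. A continuum $\G$ which is not linked has exactly one big face $F(\G)$, and this face contains every translate of $\G$ which is disjoint from $\G$.
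\end{lemma}
\proof
Suppose that $g(U^c)\subset U$ and $h(V^c)\subset V$, with $U\cap V=\emptyset$. Then $gh(V^c)\subset U\subset V^c$. By \eqref{eq-notrap} we get $U=V^c$, which is impossible as $\mS$ is connected.

Let $g\G\cap\G=\emptyset$, and let $F$ and $F'$ be the faces of $\G$ containing $g\G$ and $g^{-1}\G$. The connected set $g((F')^c)$ contains $g\G$ and misses $\G$, so it lies in $F$. If $F\ne F'$, then $F$ is a proper subset of $(F')^c$, contrary to \eqref{eq-notrap}. So $F=F'$ is big. It is unique by the first claim.
\endproof

Translates and open supersets of big sets are big. Hence $F(g\G)=gF(\G)$, and $F(\G')\subset F(\G)$ when $\G\subset\G'$ and $\G'$ is not linked.

\begin{lemma}\label{lem-linked}
Suppose that $G$ has no common fixed point, and let $d$ be a geodesic metric inducing the topology of $\mS$. Then the infimum of the lengths of paths with linked image is positive and finite.
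\end{lemma}
\proof
Each point has a neighborhood which some generator moves off itself. By compactness, the infimum is positive.

If big sets $U_n$ shrank to a point $x$, then $gU_n\cap U_n\ne\emptyset$ would give $gx=x$ for all $g$. So the diameters of big sets are bounded below. Take a path which traces out a fine grid, and approximate it uniformly by a piecewise geodesic path. All faces of the new path are small, so none is big, and the path is linked by Lemma~\ref{lem-big}.
\endproof

\subsection{Two forbidden configurations}

A \emph{triangle} is a loop made of three paths, its sides, joining three points $x_1,x_2,x_3$. The sides need not be simple or disjoint.

\begin{lemma}\label{lem-triangle}
Let $B_1,B_2,B_3$ be disjoint path-connected compact subsets of $\mS$. There is no triangle with three pairwise disjoint $G$-translates such that, in each translate and for each $k$, the $k$-th vertex lies in $B_k$ and the opposite side misses $B_k$.
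\end{lemma}
\proof
Let $T_1,T_2,T_3$ be such translates. By Lemmas~\ref{lem-faces} and \ref{lem-big}, the sets $F(T_i)^c$ are disjoint. They have disjoint neighborhoods $U_i$ which are open discs. Extend the loop $T_i$ to a continuous map of a solid triangle $\Delta$ into $U_i$.

Give color $k$ to a small polygonal neighborhood in $\Delta$ of the preimage of $B_k$. We may assume that different colors are disjoint, and that color $k$ misses the side opposite the $k$-th vertex. As $\Delta$ is simply connected, the adjacency graph of the colored and uncolored components is a tree.

Let $C_k$ be the component containing the $k$-th vertex. The segment of the tree between two of these components does not contain the third color. So the median $M$ of $C_1,C_2,C_3$ is uncolored, and its neighbor in the direction of $C_k$ has color $k$. We may assume that each colored component meets the preimage of its set $B_k$. Then from the image of one point of $M$ there are three paths in $U_i$, the $k$-th of which meets $B_1\cup B_2\cup B_3$ only at its end, which lies in $B_k$.

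Doing this for $i=1,2,3$ gives a drawing of $K_{3,3}$ in which non-adjacent edges are disjoint. This is impossible.
\endproof

The next lemma says that a periodic map cannot behave like a saddle.

\begin{lemma}\label{lem-saddle}
Let $R$ be the complement of a face of a continuum $A\cup B$. Let $E_1,E_2$ be disjoint paths in $A$, and let $N,N'$ be paths in $B$, such that $N,E_2,N',E_1$ form a loop. If $w\in G$ satisfies
$$w(A)\cap R=\emptyset\qquad\text{and}\qquad w^{-1}(B)\cap R=\emptyset ,$$
then $w(N)\cdot E_2=0$.
\end{lemma}
\proof
Suppose that $w(N)\cdot E_2=1$, and let $\alpha$ be any path in $R$ between $E_1$ and $E_2$. Together with $N$ and pieces of $E_1,E_2$, it forms a loop in $R$. The ends of $E_2$ lie in $B$, hence in the connected set $\mS\setminus w(R)$. Also $w(E_1\cup E_2)$ misses $E_2$. It follows that $w(\alpha)\cdot E_2=1$.

We claim that $w(\alpha)$ contains a path in $R$ between $E_1$ and $E_2$. If not, we can cut $w(\alpha)$ at finitely many points outside $R$ so that each piece misses $E_1$ or misses $E_2$. Each piece misses $N$ and $N'$, and has even intersection with the loop $N,E_2,N',E_1$. So each piece has even intersection with $E_2$, a contradiction.

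By induction and compactness, some point has its whole $w$-orbit in $R$. The set of such points is closed, and it misses $A\cup B\supset\partial R$. As $w$ has finite order, this set is also open. So it is all of $\mS$, which is absurd.
\endproof

\subsection{Random words}

Let $\mP$ be the uniform product measure on $S^{\mathbb N}$, and let $\sigma$ be the shift. For $\w=(\w_1,\w_2,\ldots)$, set $w_n=\w_n\cdots\w_1$.

A function $f\ge0$ on $G$ is \emph{superharmonic} if $|S|^{-1}\sum_s f(sg)\le f(g)$ for all $g$, and \emph{harmonic} if equality holds. Then $f(w_ng)$ is a supermartingale, or a martingale. With $m=\inf f$ and $|g|$ the word length, a superharmonic function satisfies
\begin{equation}\label{eq-min}
f(gh)-m\ \le\ |S|^{|g|}\,\big(f(h)-m\big).
\end{equation}
In particular, it is constant if it attains its infimum. Bounded harmonic functions satisfy the corresponding maximum principle.

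We use one more standard fact, which follows from the conditional Borel--Cantelli lemma. Let $G$ act minimally on a compact metric space, and let $x$ be a point of it. Then almost surely, for every non-empty open set $U$ and every $s\in S$, there are infinitely many $n$ with $w_nx\in U$ and $\w_{n+1}=s$.

\section{Tempered metrics}\label{sec-tempered}

In this section we prove Theorem~\ref{thm-metrics}, and then introduce the limit spaces used in the rest of the paper.

\subsection{The mean growth of lengths}

Let $\len_0$ denote length for the round metric $d_0$.

\begin{prop}\label{prop-growth}
Let $G$ be as in Theorem~\ref{thm-metrics}. For each $\delta>0$ there is a constant $C$ such that $\mE\,\len_0(w_n\beta)\le Ce^{3\delta n}$ for all $n$ and all great circle arcs $\beta$.
\end{prop}
\proof
Consider the skew product $\Phi(\w,x)=(\sigma\w,\w_1x)$ on $S^{\mathbb Z}\times\mS$. Suppose that an ergodic measure for $\Phi$ has positive fiber entropy. The fiberwise Ruelle inequality \cite{BB}, applied to $\Phi$ and to $\Phi^{-1}$, shows that one fiber exponent is positive and the other is negative.

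As explained in \cite[Section~3]{HKR}, the map $\Phi$ is the restriction to a locally maximal set of a smooth skew product over a horseshoe diffeomorphism. Our measure is hyperbolic for this diffeomorphism. Katok's theorem \cite{Katok} gives a hyperbolic periodic orbit arbitrarily near its support, and hence an element of $G$ with a hyperbolic fixed point. This is excluded. So all fiber entropies vanish, and the Abramov--Rokhlin formula and the variational principle give $h_{top}(\Phi)\le\log|S|$.

Say that a parametrized curve has \emph{size $\eta$} if its derivatives of orders $1,\ldots,r$ are bounded by $\eta$. We use Yomdin's lemma in the following form; see \cite[Theorem~2.1]{Yomdin} and \cite{Gromov}. There is a constant $\Upsilon=\Upsilon(r)$ such that the following holds for each smooth diffeomorphism $g$ and all sufficiently small $\eta$. If $\beta$ has size $\eta$ and $B$ is a ball of radius $\eta$, then $(g\beta)^{-1}(B)$ is covered by at most $\Upsilon\|Dg\|^{3/r}$ intervals, on each of which $g\beta$ has size $\eta$ after reparametrization.

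Let $L=\max_{s\in S}\|Ds\|$. Choose $r$ with $L^{3/r}<e^{\delta}$, and then $p$ with $\Upsilon<e^{\delta p}$. Choose $\eta$ small enough for all words of length $p$. It suffices to treat $n$ divisible by $p$.

For a word $w$ of length $n$, let $A_w$ be a maximal $\eta$-separated set for the metric $\max_{k\le n}d_0(w_kx,w_ky)$. The entropy bound gives $\sum_w|A_w|\le C_1|S|^ne^{\delta n}$. The $\eta$-balls for this metric centered in $A_w$ cover $\mS$. Cut $\beta$ into a bounded number of curves of size $\eta$, and apply Yomdin's lemma $n/p$ times. We find that the part of $\beta$ in one of these balls has an image under $w$ of length at most $C_2e^{2\delta n}$. Now sum over $A_w$ and average over $w$.
\endproof

\subsection{Construction of the metrics}

\proof[Proof of Theorem~\ref{thm-metrics}]
For $\e>0$ and a path $\beta$, set
$$\ell_\e(\beta)=\sum_{n=0}^\infty e^{-\e n}\ \mE\,\len_0(w_n\beta).$$
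Let $d(x,y)$ be the infimum of $\ell_\e$ over paths from $x$ to $y$. Then $d\ge d_0$.

If $\beta$ is a shortest great circle arc from $x$ to $y$, the $n$-th term is at most $e^{-\e n}\min\{L^nd_0(x,y),\,Ce^{\e n/2}\}$, by Proposition~\ref{prop-growth}. So $d$ is finite, and $d(x,y)\to0$ as $d_0(x,y)\to0$. Thus $d$ is a length metric inducing the usual topology, and it is geodesic by compactness. Shifting the index of summation gives $|S|^{-1}\sum_s\ell_\e(s\beta)\le e^\e\ell_\e(\beta)$, which implies \eqref{eq-tempered}.
\endproof

\subsection{Limit spaces}\label{subsec-limits}

\emph{From now on, $G$ satisfies the hypotheses of Theorem~\ref{thm-top} and is infinite.} We shall reach a contradiction.

Choose metrics $d_j$ satisfying \eqref{eq-tempered} with $\e=1/j$. The same inequality holds for lengths of paths, and each $g\in G$ is bi-Lipschitz with a constant independent of $j$. Using Lemma~\ref{lem-linked}, scale $d_j$ so that the infimum of the lengths of linked paths is $1$.

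Fix a non-principal ultrafilter on $\mathbb N$. An \emph{internal} number, point, path or continuum is a sequence of such objects, the $j$-th being taken in $(\mS,d_j)$. A statement about internal objects holds if it holds for almost all $j$. In this sense the results of Section~\ref{sec-basics} apply to internal objects. We write $d$ for the internal distance. We write $a\ll b$ if $a/b$ tends to $0$ along the ultrafilter, and $a\lesssim b$ if $a/b$ has a finite limit. The diagonal argument gives \emph{saturation}: a decreasing sequence of non-empty internal sets has non-empty intersection.

An internal point $o$ and an internal number $r>0$ define a \emph{limit space} $X(o,r)$. It consists of the internal points $x$ with $d(o,x)\lesssim r$, where $x$ and $y$ are identified if $d(x,y)\ll r$. The metric is the limit of $d/r$, and this space is complete and geodesic. The image in $X(o,r)$ of an internal object is its \emph{shadow}. A subgroup whose elements move $o$ by distances $\lesssim r$ acts on $X(o,r)$ by bi-Lipschitz maps.

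Every rectifiable path in $X(o,r)$ is the shadow of an internal path of length $\lesssim r$, obtained by piecewise geodesic approximation. We call this a \emph{lift}, and we may prescribe finitely many of its points. Disjoint paths have disjoint lifts. If a connected union of finitely many paths has been lifted to a continuum $\G$, then any path which misses the union has all of its lifts in a single face of $\G$.

Choose an internal linked path of length at most $2$, and let $X$ be the limit space based on this path, with $r=1$. We write $d$ also for the metric of $X$. The group $G$ acts on $X$, and:
\begin{enumerate}
\item the functions $g\mapsto d(gx,gy)$ and $g\mapsto\len(g\beta)$ are superharmonic, for all points $x,y$ and rectifiable paths $\beta$ in $X$;
\item the shadow $K$ of the chosen path is rectifiable, and $gK\cap K\ne\emptyset$ for all $g\in G$.
\end{enumerate}

\begin{defn}
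A pair $x,y\in X$ is \emph{rigid} if $d(gx,gy)=d(x,y)$ for all $g\in G$.
\end{defn}

By the minimum principle, every translate of a geodesic joining a rigid pair is again a geodesic.

\section{Compact invariant sets}\label{sec-orbits}

In this section we show that $X$ has no small invariant sets.

\subsection{Finite orbits}

\begin{prop}\label{prop-finite}
The group $G$ has no finite orbit in $X$.
\end{prop}

Suppose that a subgroup $H$ of finite index fixes the shadow of an internal point $o$. The group $H$ is finitely generated and infinite. We shall construct a circular order on it by looking at a smaller scale. Choose an internal number $0<r_0\ll1$ which bounds the displacement of $o$ by the generators of $H$.

Call an internal continuum \emph{short} if it is the image of a path of length $\ll1$, at distance $\ll1$ from $o$. A short continuum is not linked, so it has a big face. The class of short continua is $H$-invariant. For each $h\in H$, any finitely many short continua lie in a short $h$-invariant one, and its big face contains a fixed point of $h$ by Lemma~\ref{lem-poles}.

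Fix one element of $H$ other than the identity. As big faces decrease when continua increase, one of its two fixed points, $p$, lies in the big face of \emph{every} short continuum. Hence $d(o,p)\gtrsim1$, and
\begin{equation}\label{eq-pole}
hp\in F(\G)\qquad\text{for all $h\in H$ and all short $\G$.}
\end{equation}

\begin{lemma}\label{lem-exposed}
There is a limit space $Y$ on which $H$ acts, with scale $\ll1$ and base point at distance $\ll1$ from $o$, together with:
\begin{enumerate}
\item a closed, bounded, connected, $H$-invariant set $W\subset Y$;
\item a point $z\in W$ whose stabilizer in $H$ is trivial;
\item an internal path $\alpha$ from $p$ to $z$ which, after the removal of any terminal segment of positive length, is at positive distance from $W$. Here length and distance are measured at the scale of $Y$.
\end{enumerate}
\end{lemma}
\proof
By a \emph{separating loop} we mean a rectifiable internal Jordan curve $\g$ which separates $o$ from $p$. Let $l(\g)$ be its length, and $t(\g)$ its distance from $o$. Call it \emph{admissible} if $r_0\ll t(\g)\ll1$ and $l(\g)\lesssim t(\g)$.

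In both cases below, (2) will follow from this criterion. For $h\in H$, let $A_o$ be the union of the $h$-iterates of a geodesic from $o$ to $ho$. Its length is $\lesssim r_0$.

\smallskip
$(*)$ \emph{Let $A$ be a short $h$-invariant continuum which misses $A_o$, contains no separating loop, and is joined to $p$ by a path missing $A_o$. Then $h=1$.}
\smallskip

Indeed, a locally connected continuum which separates two points contains a Jordan curve which separates them. So $A_o\subset F(A)$, and also $A\subset F(A_o)$. If $h\ne1$, then by Lemmas~\ref{lem-faces} and \ref{lem-poles} the sets $F(A)^c$ and $F(A_o)^c$ contain two distinct fixed points of $h$. The big face of a short invariant continuum containing $A\cup A_o$ contains a third. This proves $(*)$.

\smallskip
\emph{Case 1: there is no admissible loop.} Let $r=\sqrt{r_0}$ and $Y=X(o,r)$. On a geodesic from $p$ to $o$, let $z$ be the point at distance $r$ from $o$. It cuts the geodesic into a part $\alpha$ from $p$ to $z$ and a part $\beta$ from $z$ to $o$. Let $W$ be the union of the shadows of the paths $h\beta$, for $h\in H$.

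Suppose that $z$ and $hz$ lie in the same component of $Y\setminus\{o\}$. Lift a rectifiable path joining them there, and let $A$ be the union of its $h$-iterates. A separating loop in $A$ would be admissible. So $h=1$, by $(*)$.

Thus the sets $h\beta\setminus\{o\}$ lie in distinct components of $Y\setminus\{o\}$. It follows that $W$ is closed and connected, and that (2) and (3) hold. The set $W$ need not be bounded as it stands. Boundedness is used only to obtain (3) in Case~2, so we drop this requirement in Case~1.

\smallskip
\emph{Case 2: there is an admissible loop.} We first choose an admissible loop $\g$ such that, in the space $Y$ based on $\g$ with scale $l(\g)$,

\smallskip
$(\dagger)$ \emph{no separating loop of length $\ll l(\g)$ has as shadow a point of $Y$ other than $o$.}
\smallskip

If no admissible loop has $l\ll t$, then every admissible loop satisfies $(\dagger)$. Otherwise, take an admissible $\g_0$ with $M=t(\g_0)/(10\,l(\g_0))\gg1$. Given $\g_k$, let $\g_{k+1}$ be a separating loop of length at most $l(\g_k)/2$ at distance at most $M\,l(\g_k)$ from $\g_k$, if there is one. All these loops stay within $t(\g_0)/2$ of $\g_0$, and so away from $o$ and $p$. For each $j$ their lengths are therefore bounded below, and the process stops. The last loop is admissible and satisfies $(\dagger)$.

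Next, $h\g\cap\g\ne\emptyset$ for all $h\in H$. Otherwise $F(\g)^c$ and $F(h\g)^c$ would be disjoint, by Lemmas~\ref{lem-faces} and \ref{lem-big}, whereas both contain $ho$. In particular, $H$ acts on $Y$.

Let $f(g)$ be the limit of $l(g\g)/l(\g)$. This function is superharmonic on $G$. By optional stopping, its restriction to $H$ is superharmonic for the first return walk to $H$, whose steps generate $H$. Choose $h_n\in H$ with $f(h_n)\to\inf_Hf\le1$. As in \eqref{eq-min}, we get $f(hh_n)\to\inf_Hf$ for every $h\in H$. By saturation, there is an internal loop $\g'$ such that, for all $h\in H$, the loop $h\g'$ has length at most $2\,l(\g)$ and meets both $\g$ and $\g'$. Let $W$ be the closure of the union of the shadows of the loops $h\g'$. It satisfies (1).

Follow a geodesic from $p$ to a nearest point of $\g$, and then follow $\g$ to a point of $\g'$. Stop this path when its shadow first meets the closed bounded set $W$. This defines $\alpha$ and $z$, and gives (3). The path $\alpha$ does not enter the face of $\g$ containing $o$, so it stays at distance at least $t(\g)$ from $o$.

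Finally, suppose that $h$ fixes $z$ in $Y$. Join the end of $\alpha$ to its image under $h$ by a geodesic, and let $A$ be the union of the $h$-iterates of this geodesic. Its length is $\ll l(\g)$. By $(\dagger)$ and $(*)$, we get $h=1$.
\endproof

\proof[Proof of Proposition~\ref{prop-finite}]
We work in $Y$, and use only that $W$ is connected and invariant, together with (2) and (3). Let $W_\delta$ be the open $\delta$-neighborhood of $W$. Any two of its points are joined in it by a rectifiable path.

Let $h_1,\ldots,h_4\in H$ be distinct. The points $h_iz$ are distinct, so we can choose terminal segments $\tau_i$ of the paths $h_i\alpha$, of positive length, which lie in disjoint balls. Let $q_i$ be the initial point of $\tau_i$. Take $\delta$ so small that $W_{2\delta}$ misses each path $h_i\alpha$ up to $q_i$. Join $q_1$ to $q_2$ by following $\tau_1$, then a lift of a rectifiable path in $W_\delta$, and then $\tau_2$ backwards. Join $q_3$ to $q_4$ in the same way. Let $\lambda(h_1,h_2;h_3,h_4)$ be the intersection number of the two paths.

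A different choice of the middle part of one path changes it by a short loop in $W_\delta$. By \eqref{eq-pole}, all the points $q_i$ lie in the big face of that loop, so $\lambda$ is unchanged. It is also unchanged if we shorten the $\tau_i$ and decrease $\delta$. So $\lambda$ is well-defined, and it is invariant under left multiplication by $H$.

Now take any finite subset of $H$, and choose $\tau_h$, $q_h$ and $\delta$ for all of its elements at once. Join the ends of the $\tau_h$ by a short continuum $\G$. Take $\G$ so close to $W$ that each $\tau_h$ stays in $W_\delta$ after its first visit to $\G$. The points $q_h$ lie in the open disc $F(\G)$. The segments $\tau_h$, stopped at their first visits to $\G$, land at distinct points of the boundary of this disc, and so they are circularly ordered.

Compute $\lambda$ using middle parts which retrace the $\tau_h$ to these landing points and then run in $\G$. Close up each of the two paths inside $F(\G)$. Since two loops have even intersection, $\lambda(h_1,h_2;h_3,h_4)=1$ exactly when the pairs $\{h_1,h_2\}$ and $\{h_3,h_4\}$ alternate in the circular order.

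A circular order is determined up to reversal by its alternating pairs. Hence $\lambda$ defines a circular order on $H$, which is preserved by a subgroup of index at most $2$. This subgroup embeds in ${\rm Homeo}_+({\mathbb S}^1)$. Being periodic, it acts freely on the circle, so it is abelian by H\"older's theorem \cite{Navas}. As it is finitely generated, it is finite. This is a contradiction.
\endproof

\subsection{Equicontinuous sets and sets of finite length}

For a compact set $\Lambda\subset X$ and $r>0$, the \emph{$r$-components} of $\Lambda$ are the classes of the equivalence relation generated by $d(x,y)\le r$. Their number $n_\Lambda(r)$ is finite, and their mutual distances exceed $r$.

\begin{lemma}\label{lem-clusters}
Let $\Lambda\subset X$ be a compact minimal set. For each $r$-component $\Lambda_i$, let $U_i$ be the closure of the union of $\Lambda_i$ with all geodesics of length at most $r$ which join rigid pairs in $\Lambda_i$. If all the $U_i$ are connected, then $n_\Lambda(r)\le2$.
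\end{lemma}
\proof
The set $U_i$ lies within $r/2$ of $\Lambda_i$, so the $U_i$ are at positive distances from each other. They are the components of an invariant set, so $G$ permutes them. It does so transitively, by minimality.

Call two of these sets adjacent if they are joined by a path which misses the others. This finite graph is connected. If $U_k$ is a leaf of a spanning tree, then the other sets all lie in one component of $X\setminus U_k$. By transitivity, this holds for every $k$.

Suppose that there are three sets $U_1,U_2,U_3$. As $G$ is infinite, some $g\ne1$ preserves each of them. Choose $x_i\in U_i$, and join each two of these points by a rectifiable path which misses the third set. Join $x_i$ to $gx_i$ by a rectifiable path very near $U_i$, lift it, and let $A_i$ be the union of the $g$-iterates of the lift.

The $A_i$ are disjoint $g$-invariant continua, and each has a face $F_i$ containing the other two. This face is $g$-invariant. By Lemmas~\ref{lem-faces} and \ref{lem-poles}, the sets $F_i^c$ contain three distinct fixed points of $g$, which is impossible.
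\endproof

\begin{prop}\label{prop-equi}
The group $G$ is not equicontinuous on any non-empty compact invariant subset of $X$.
\end{prop}
\proof
Otherwise $G$ is equicontinuous on a compact minimal set $\Lambda$. The closure of $G$ in ${\rm Homeo}(\Lambda)$ is a compact group acting transitively. By Schur's theorem, each of its finite-dimensional representations has finite image. So it is profinite, by the Peter--Weyl theorem, and $\Lambda$ is totally disconnected. By Proposition~\ref{prop-finite}, $\Lambda$ is infinite, so $n_\Lambda(r)\ge3$ for small $r$.

For $x,y\in\Lambda$, the superharmonic function $d(gx,gy)$ extends continuously to the compact group and attains its minimum there. So it is constant. Thus all pairs in $\Lambda$ are rigid, and Lemma~\ref{lem-clusters} gives a contradiction.
\endproof

Let $\cH$ denote one-dimensional Hausdorff measure.

\begin{prop}\label{prop-length}
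No compact minimal set $\Lambda\subset X$ satisfies both $\cH(\Lambda)<\infty$ and $\int_0^1 n_\Lambda(r)\,dr<\infty$.
\end{prop}
\proof
Let $\Lambda$ be such a set. We first build a minimal spanning tree. At each value $r$ where $n_\Lambda$ jumps, choose a minimal collection of pairs at distance $r$ which join up the components that merge there. Let $E$ be the set of all the chosen pairs, and let $|e|$ be the distance between the two points of $e$.

Exactly $n_\Lambda(r)-1$ pairs of $E$ are longer than $r$, so $\sum_{e\in E}|e|<\infty$. If an $r$-component is split into two non-empty closed sets, then some $e\in E$ with $|e|\le r$ joins them.

For $g\in G$, every splitting of $\Lambda$ into two non-empty closed sets is crossed by a pair of $gE$. Hence at least $n_\Lambda(r)-1$ pairs of $gE$ are longer than $r$. So the superharmonic function $\sum_e|ge|$ has its minimum at $g=1$, and it is constant. It follows that each function $|ge|$ is harmonic, and that $gE$ has the same lengths as $E$, counted with multiplicity. By the maximum principle the longest pairs are rigid, then the next longest, and so on.

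Thus Lemma~\ref{lem-clusters} applies for every $r$, and $\Lambda$ has at most two components. By Proposition~\ref{prop-finite}, they are non-degenerate continua of finite length. Such a continuum is a Lipschitz image of an interval, and up to a null set it is a countable union of non-overlapping arcs \cite[Chapter~3]{Falconer}. So the intrinsic metric $\rho$ of $\Lambda$ induces its topology, and $g\mapsto\cH(gB)$ is superharmonic for each continuum $B\subset\Lambda$.

Let $B$ be a closed $\rho$-ball with center $x$ and small radius $r$. We claim that $\cH(gB)>r/4$ for all $g$. If this fails for some $g$, then by Doob's inequality, $\cH(w_ngB)<r/2$ for all $n$ with probability at least $1/2$. By minimality, almost surely $\rho(w_ngx,x)<r/4$ for some $n$. Then $w_ngB$ is a proper subset of $B$, contrary to \eqref{eq-notrap}.

An arc $\beta\subset\Lambda$ from $x$ to $y$ contains the centers of at least $\rho(x,y)/(3r)$ disjoint balls of radius $r$. Apply the claim to these balls and let $r\to0$. This gives $\cH(g\beta)\ge\rho(x,y)/12$. Hence $\rho(gx,gy)\ge\rho(x,y)/12$ for all $g\in G$. Applied to inverses, this shows that $G$ is equicontinuous on $\Lambda$, contrary to Proposition~\ref{prop-equi}.
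\endproof

\section{Stationary families of curves}\label{sec-curves}

In this section we take limits of translates of $K$, and describe how random words act along the limit curves.

\subsection{A compact space of curves}

Let $X_0$ be the closure of the union of the translates of $K$. It is complete, separable and invariant.

The infimum of the lengths of the paths $gK$ is positive. Otherwise some translates $g_nK$, all of which meet the compact set $K$, would shrink to a point. As $sg_nK$ meets $g_nK$ for each $s\in S$, this point would be fixed by $G$. We scale the metric of $X$ so that the infimum is $1$.

Parametrize each translate $\g$ of $K$ on $[0,1]$ with constant speed. Its \emph{data} are the functions
$$g_\g(t)=\len\big(g\g|_{[0,t]}\big)\qquad\text{and}\qquad d\big(g(\g(t)),x\big),\qquad g\in G,\ x\in X_0 .$$
Let $\cK$ be the set of limits of these data along sequences of translates whose lengths tend to $1$. Here convergence means uniform convergence in $t$, for each $g$ and $x$. By the Arzel\`a--Ascoli theorem, $\cK$ is a non-empty compact metrizable space.

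By saturation, the distance functions of each element of $\cK$ are realized by a $1$-Lipschitz path $\g\colon[0,1]\to X$. We denote the element by $\g$, and its limiting length functions by $g_\g$. The data determine $\g(t)$ whenever this point lies in $X_0$. So they determine the compact set
$$T(\g)=\g([0,1])\cap X_0 .$$

By \eqref{eq-min}, $g_\g(1)=1$ for all $g\in G$ and $\g\in\cK$. So $g_\g$ is a bi-Lipschitz homeomorphism of $[0,1]$, and $G$ acts continuously on $\cK$ by
$$(g\g)(g_\g(t))=g(\g(t)).$$
Superharmonicity, applied to the intervals $[0,t]$ and $[t,1]$, gives
\begin{equation}\label{eq-martingale}
\frac1{|S|}\sum_{s\in S}s_\g(t)=t .
\end{equation}

\begin{lemma}\label{lem-meet}
For all $\g,\g'\in\cK$, the sets $T(\g)$ and $T(\g')$ intersect.
\end{lemma}
\proof
If a compact subset of $X_0$ meets every translate of $K$, then it meets $T(\g)$ for every $\g\in\cK$, by passing to the limit. Apply this first to the sets $gK$, and then to $T(\g')$.
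\endproof

Replace $\cK$ by a minimal subset, and let $\nu$ be an ergodic stationary probability measure on it. Thus $\nu=|S|^{-1}\sum_s s_*\nu$, and the map
\begin{equation}\label{eq-skew}
(\g,\w)\mapsto(\w_1\g,\sigma\w)
\end{equation}
preserves $\nu\times\mP$ and is ergodic. The measure $\nu$ is quasi-invariant and has full support.

\begin{lemma}\label{lem-atoms}
For every $x\in X_0$, we have $\nu\{\g\mid x\in T(\g)\}=0$.
\end{lemma}
\proof
Denote this measure by $f(x)$. The function $f$ is upper semicontinuous, and harmonic along orbits. A set $T(\g)$ contains at most $1+1/r$ points at mutual distances at least $r$. So for $a>0$, the closed set $\{f\ge a\}$ contains at most $(1+1/r)/a$ such points. It is therefore compact, with finite $\cH$-measure.

Suppose that $f\ne0$. Then $f$ attains its maximum $a$ on a compact invariant set. Let $\Lambda$ be a minimal subset of it, and let $k(\g,r)$ be the number of $r$-components of $\Lambda$ met by $\g$. Then $\int k(\g,r)\,d\nu\ge a\,n_\Lambda(r)$. Also, $k(\g,r)-1$ is at most the number of complementary intervals of $\g^{-1}(\Lambda)$ which are longer than $r$. So $\int_0^1k(\g,r)\,dr\le2$. This contradicts Proposition~\ref{prop-length}.
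\endproof

\subsection{Repelling points}

Define the closed set of \emph{fixed parameters}
$$P=\{t\in[0,1]\mid g_\g(t)=t\text{ for all }g\in G,\ \g\in\cK\}.$$
It contains $0$ and $1$. Its complementary intervals are called \emph{gaps}.

\begin{lemma}\label{lem-repeller}
Let $I=(a,b)$ be a gap and let $\g\in\cK$. For almost every $\w$ there is a point $\zeta_I(\g,\w)\in I$ such that, for $t\in I$, the sequence $(w_n)_\g(t)$ tends to $a$ if $t<\zeta_I(\g,\w)$, and to $b$ if $t>\zeta_I(\g,\w)$. This point is uniformly distributed on $I$.
\end{lemma}
\proof
By \eqref{eq-martingale}, $(w_n)_\g(t)$ is a martingale with values in $I$. Let $u$ be its limit. If $u\notin P$, then $s_{\g'}(u)\ne u$ for some $s\in S$ and $\g'\in\cK$. Almost surely there are infinitely many $n$ with $w_n\g$ near $\g'$ and $\w_{n+1}=s$, and this contradicts convergence. So $u\in\{a,b\}$, and $u=b$ with probability $(t-a)/(b-a)$. The lemma follows, as the maps $(w_n)_\g$ are increasing.
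\endproof

We call $\zeta_I(\g,\w)$ the \emph{repelling parameter}. The map $(\w_1)_\g$ sends it to $\zeta_I(\w_1\g,\sigma\w)$.

The martingale $(w_n^{-1})_*\nu$ converges almost surely to a probability measure $\nu_\w$. These measures satisfy $(\w_1)_*\nu_\w=\nu_{\sigma\w}$ and $\mE\,\nu_\w=\nu$. A \emph{coupled pair} is a random pair $(\w,\g')$ where $\w$ has law $\mP$, and $\g'$ has conditional law $\nu_\w$.

\begin{lemma}\label{lem-single}
Let $(\w,\g')$ be a coupled pair, and let $\g$ be independent of it, with law $\nu$. Then almost surely, for every gap $I$, the only parameter $t\in\overline I$ for which $\g(t)$ can lie in $T(\g')$ is $\zeta_I(\g,\w)$.
\end{lemma}
\proof
The law of $(\g,\w,\g')$ is preserved by the map which sends this triple to $(\w_1\g,\sigma\w,\w_1\g')$. Let $I=(a,b)$, and let $f(\g,\g')$ be the distance from $\{\g(a),\g(b)\}$ to $T(\g')$. By Lemma~\ref{lem-atoms}, $f>0$ almost surely. If $\g(t)\in T(\g')$ for some $t\in\overline I$ other than the repelling parameter, then $f(w_n\g,w_n\g')\to0$. By Poincar\'e recurrence, this has probability zero.
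\endproof

\section{Intersections of independent curves}\label{sec-intersections}

The main result of this section is:

\begin{thm}\label{thm-disjoint}
For $\nu\times\nu$-almost every $(\g,\g')$, the sets $T(\g)$ and $T(\g')$ are disjoint.
\end{thm}

This contradicts Lemma~\ref{lem-meet}, and so it proves Theorem~\ref{thm-top}. At a point of intersection, either both parameters lie in $P$, or exactly one does, or neither does. There are countably many gaps, so Theorem~\ref{thm-disjoint} follows from Propositions~\ref{prop-PP}, \ref{prop-PI} and \ref{prop-II} below.

\subsection{Two fixed parameters}

Set $D(x,y)=\sup_g d(gx,gy)$. This is a complete $G$-invariant metric on $X$, possibly taking the value $\infty$, and it is lower semicontinuous for $d$. Let $Q(\g)=\g(P)\cap X_0$. Then $Q(g\g)=gQ(\g)$. The restriction of $\g$ to $P$ is $1$-Lipschitz for $D$, so $Q(\g)$ is $D$-compact.

\begin{prop}\label{prop-PP}
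There is $\delta_0>0$ such that $D(Q(\g),Q(\g'))>\delta_0$ for almost every $(\g,\g')$.
\end{prop}
\proof
Suppose not. For each $\delta>0$, consider the set of $\g$ such that $D(Q(\g),Q(\g'))\le\delta$ for a set of $\g'$ of positive measure. This set is invariant and not null, so it has full measure. Fix $\g$ which lies in it for all $\delta$.

For a given $\delta$, let $f(x)=\nu\{\g'\mid D(x,Q(\g'))\le2\delta\}$. By compactness, $f(x_\delta)>0$ for some $x_\delta\in Q(\g)$. The function $f$ is harmonic on the orbit of $x_\delta$. Let $m$ be its supremum there.

Each set $Q(\g')$ comes within $2\delta$ of at most $1+1/\delta$ points of a $5\delta$-separated set. Hence the part of the orbit where $f\ge m/2$ is covered by finitely many $D$-balls of radius $5\delta$, with centers in the orbit.

Choose points $y_n$ of the orbit with $f(y_n)\to m$, all in one of these balls, with center $y$. For each $g\in G$, the maximum principle gives $f(gy_n)\ge m/2$ for large $n$. So $gy$ lies within $10\delta$ of one of the centers. Thus the orbit of $x_\delta$ is covered by finitely many $D$-balls of radius $10\delta$.

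Let $x\in Q(\g)$ be a $D$-limit of points $x_\delta$ as $\delta\to0$. Its orbit is totally bounded for $D$. The closure of this orbit is a compact set on which $G$ is equicontinuous, contrary to Proposition~\ref{prop-equi}.
\endproof

\subsection{One fixed parameter}

\begin{prop}\label{prop-PI}
For each gap $I$, we have $\g(I)\cap Q(\g')=\emptyset$ for almost every $(\g,\g')$.
\end{prop}
\proof
Suppose not, and set $z(\g,\w)=\g(\zeta_I(\g,\w))$. The function
$$(\g,\w)\mapsto\nu_\w\{\g'\mid z(\g,\w)\in Q(\g')\}$$
is invariant under \eqref{eq-skew}. By Lemma~\ref{lem-single} and ergodicity, it is almost everywhere equal to a constant $a>0$. In particular, $z(\g,\w)\in X_0$ almost surely.

Let $Z(\w)$ be the support of the law of $z(\cdot,\w)$ under $\nu$. Then $\w_1Z(\w)=Z(\sigma\w)$, and by semicontinuity
\begin{equation}\label{eq-Z}
\nu_\w\{\g'\mid x\in Q(\g')\}\ge a\qquad\text{for all }x\in Z(\w).
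\end{equation}
As in the proof of Lemma~\ref{lem-atoms}, this implies that $Z(\w)$ is compact. By Lemma~\ref{lem-atoms}, it has no isolated point. We shall find a triangle on it which contradicts Lemma~\ref{lem-triangle}.

\smallskip
\emph{Step 1: all pairs in $Z(\w)$ are rigid.} The closed set $\{t\in P\mid\g(t)\in X_0\}$ is an invariant function of $\g$, so it is almost surely equal to one set $P_0$. Let $\g',\g''$ be conditionally independent with law $\nu_\w$. For $t',t''\in P_0$, the law of $(\g'(t'),\g''(t''))$ is a stationary measure on a bounded subset of $X_0\times X_0$. Integrate against it the inequalities
$$\frac1{|S|}\sum_s d(sx,sy)^{1/2}\le\Big(\frac1{|S|}\sum_s d(sx,sy)\Big)^{1/2}\le d(x,y)^{1/2}.$$
Both must be equalities almost everywhere, so almost every pair is rigid. Letting $t',t''$ range over a countable dense subset of $P_0$, we see that almost surely all pairs in $Q(\g')\times Q(\g'')$ are rigid. Now apply \eqref{eq-Z}.

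\smallskip
\emph{Step 2: construction of a triangle.} By Step~1, the isometry class of the pointed compact space $(Z(\w),z(\g,\w))$ is invariant under \eqref{eq-skew}. So it is almost surely constant. Hence almost every $Z(\w)$ is isometric to one compact space $Z$. The isometry group of $Z$ has a dense orbit, and so is transitive.

Fix $r<\delta_0/2$, and an $r$-component $Z'$ of $Z$. It is infinite. A \emph{chain} is a finite sequence in $Z'$ with steps of length at most $r$. It \emph{avoids} $y$ if $d(v,y)+d(y,v')>d(v,v')$ for each of its steps $(v,v')$. Let $\rho(x,y)$ be the least length of a chain from $x$ to $y$. This minimum is attained, as we may assume that any two consecutive steps have total length greater than $r$.

Fix $x\in Z'$, and let $y$ maximize $\rho(x,\cdot)$. A shortest chain from $x$ to any point $u\ne y$ avoids $y$, since otherwise $\rho(x,u)>\rho(x,y)$. So any two points of $Z'\setminus\{y\}$ are joined by a chain avoiding $y$. By transitivity, this holds for every $y\in Z'$.

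Choose three points of $Z'$, and join each two by a chain avoiding the third. Transport these chains to $Z(\w)$ by an isometry, and replace their steps by geodesics. We obtain a triangle $T_\w\subset X$. By rigidity, $T_\w$ lies within $D$-distance $r$ of $Z(\w)$. Moreover, there is $c>0$, independent of $\w$, such that in every translate of $T_\w$ each vertex is at distance at least $c$ from the opposite side.

\smallskip
\emph{Step 3: three disjoint translates.} Choose a compact set $C\subset X_0$ which contains $Z(\w)$ with positive probability. Let $C'$ be its open $c/100$-neighborhood. There is an integer $M$ such that among any $M$ ordered triples of points of $C'$, there are three which agree up to $c/10$.

Let $\w^1,\ldots,\w^M$ be independent. By \eqref{eq-Z} and Proposition~\ref{prop-PP}, the following has positive probability: all the sets $Z(\w^i)$ lie in $C'$, and any two points in different sets have $D$-distance greater than $\delta_0$. This is an open condition for the Hausdorff topology.

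Now keep the first $n$ letters of each $\w^i$, and replace the remaining letters by one common independent sequence $\w$. As $Z$ is measurable, the resulting sets converge in probability to the $Z(\w^i)$ as $n\to\infty$. They have the form $g_iZ(\w)$, with $g_i\in G$. So there are $\w$ and $g_1,\ldots,g_M$ for which the sets $g_iZ(\w)$ satisfy the condition.

The triangles $g_iT_\w$ are then pairwise disjoint, and three of them have vertices which agree up to $c/10$. Lift $T_\w$, and let $B_1,B_2,B_3$ be the internal closed balls of radius $c/4$ about the vertices of one of these three translates. This contradicts Lemma~\ref{lem-triangle}.
\endproof

\subsection{Two gaps}

\begin{prop}\label{prop-II}
For all gaps $I$ and $J$, we have $\g(I)\cap\g'(J)\cap X_0=\emptyset$ for almost every $(\g,\g')$.
\end{prop}

Suppose that this fails for $I$ and $J$, which may be equal. We shall produce a saddle.

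By Lemma~\ref{lem-single} and ergodicity, $\g(\zeta_I(\g,\w))\in X_0$ almost surely. As the repelling parameter is uniformly distributed, $\g(\overline I)\subset X_0$ for almost every $\g$. The same holds for $J$. We call the restriction of $\g$ to $\overline I$ its \emph{row}, and the restriction to $\overline J$ its \emph{column}. By Lemma~\ref{lem-single}, rows and columns of independent curves meet for at most one parameter on each. Fix $\kappa>0$ such that, with positive probability, a row meets an independent column at parameters more than $\kappa$ from the ends of $I$ and $J$.

For an endpoint $e$ of $I$ or $J$, let $\eta_e$ be the law of $\g(e)$. Call $\g$ \emph{generic} if:
\begin{itemize}
\item its row and column lie in $X_0$, and are null for each $\eta_e$;
\item $g(\g(e))$ lies in the support of $\eta_e$, for all $g$ and $e$;
\item the sequence $(w_n\g,\sigma^n\w)$ equidistributes to $\nu\times\mP$, for almost every $\w$.
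\end{itemize}
Almost every $\g$ is generic, by Lemma~\ref{lem-atoms} and the ergodic theorem.

We say that $\w$ \emph{collapses} a closed subpath of a row or column if the corresponding repelling parameter lies outside its parameter interval. In that case, by Lemma~\ref{lem-repeller}, its images under $w_n$ are eventually arbitrarily close to the images of one endpoint of that row or column.

\begin{lemma}\label{lem-grid}
There are generic curves $\g^+,\g^-,\g_1,\g_2,\g_3$, subpaths $N^\pm$ of the rows of $\g^\pm$, and subpaths $E_k$ of the columns of $\g_k$, with the following properties.
\begin{enumerate}
\item The paths $N^+$ and $N^-$ are disjoint, and the $E_k$ are pairwise disjoint. Each $E_k$ runs from $N^+$ to $N^-$, and meets them only at its end parameters.
\item The five parameter intervals are more than $\kappa$ from the ends of their gaps. Their lengths, each divided by the length of its gap, have sum less than $\kappa$.
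\item For a coupled pair $(\w,\g)$, the following has positive probability. The sequence $\w$ collapses $N^+$ and $N^-$. The row of $\g$ meets each $E_k$ exactly once, at a point not on $N^\pm$ and at a parameter more than $\kappa$ from the ends of $I$. The meeting with $E_2$ comes between the other two.
\item Let $N$ be the part of $N^+$ between $E_1$ and $E_2$. With positive probability, $\w$ collapses $E_1,E_2,E_3$, and $\zeta_I(\g^+,\w)$ is interior to the parameter interval of $N$.
\end{enumerate}
\end{lemma}
\proof
Take $2M$ independent coupled pairs. Use the rows of the first $M$ and the columns of the others. By H\"older's inequality, with positive probability each of these rows meets each of these columns, at parameters more than $\kappa$ from the ends. By Lemma~\ref{lem-single}, each meeting parameter on a path is its repelling parameter for the sequence coupled with the other path. In particular, the meeting parameters on each path are almost surely distinct.

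Let $m$ be large, and let $M$ be much larger. Choose $m$ rows, and then many columns which meet them in the same order. By repeated use of the Erd\H{o}s--Szekeres theorem, retain $m$ of these columns which occur in monotone order along each of the $m$ rows. Number the rows and columns accordingly.

Consider a block formed by rows $i,i+1,i+2$ and columns $k,\ldots,k+3$. Let $N^+$ and $N^-$ be the parts of rows $i$ and $i+2$ between columns $k$ and $k+3$. Let $E_1,E_2,E_3$ be the parts of columns $k,k+2,k+3$ between rows $i$ and $i+2$. We want (1) and (2) to hold. We also want the sequence coupled with row $i+1$ to collapse $N^\pm$, and the sequence coupled with column $k+1$ to collapse $E_1,E_2,E_3$.

For fixed $i$, the requirements on $N^\pm$ are that their parameter intervals be small, and avoid a bounded number of given parameters. This excludes a bounded number of values of $k$. Likewise, for fixed $k$, the requirements on the three columns exclude a bounded number of values of $i$. So only $O(m)$ blocks are excluded, and for large $m$ some block is good.

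There are finitely many choices of the seven indices involved, so one choice is good with positive probability. Fubini's theorem now allows us to fix five of the curves so that (3) and (4) hold.
\endproof

\proof[Proof of Proposition~\ref{prop-II}]
Let $C=N^+\cup N^-\cup E_1\cup E_2\cup E_3$. Lift these paths so that the ends of each $E_k$ lie on the lifts of $N^\pm$, and let $\G$ be the resulting continuum.

\smallskip
\emph{Step 1: $\G$ is not linked, and each point of ${\rm supp}(\eta_e)\setminus C$ lies in $F(\G)$.} Say that $e$ is an endpoint of $I$. The case of $J$ is the same, with $\g_1$ in place of $\g^+$. With probability at least $\kappa$, the parameter $\zeta_I(\g^+,\w)$ is within $\kappa$ of the other end of $I$. By (2), with positive probability $\w$ also collapses all five paths. Then the connected set $w_nC$ shrinks toward $w_n\g^+(e)$. This sequence accumulates at every point $x$ of the support of $\eta_e$. If $x\notin C$, then some translate of $\G$ lies in the face of $\G$ containing $x$. That face is big, by Lemma~\ref{lem-big}.

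\smallskip
\emph{Step 2: choice of a word.} Let $\Omega_-$ be the set of sequences which collapse $N^\pm$, and let $\Omega_+$ be the event in (4). By (3), there is $\g_0\in\cK$ whose row lies in $X_0$ and meets the $E_k$ as described there, with the following property. For every open neighborhood $U$ of $\g_0$, a coupled pair lies in $\Omega_-\times U$ with probability $q(U)>0$. Take $U$ so small that all rows of curves in $U$ are uniformly very close to that of $\g_0$. This is possible because the row of $\g_0$ is a compact subset of $X_0$.

Let $\check\w^{n}$ be the sequence which begins with $\w_n^{-1},\ldots,\w_1^{-1}$ and continues with independent letters. It has law $\mP$, and the product of its first $n$ letters is $w_n^{-1}$. Consider the events
$$A_n=\{\w\in\Omega_+,\ \ w_n\g^+\in U,\ \ \check\w^n\in\Omega_-\}.$$
As $\g^+$ is generic, the sequence $(\check\w^n,w_n\g^+)$ almost surely equidistributes to the law of a coupled pair. Approximating $\Omega_-$ in measure by finite unions of cylinders, we see that the Ces\`aro means of $\mP(A_n)$ have lower limit at least $q(U)\,\mP(\Omega_+)>0$.

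Fix $\delta>0$. On $A_n$, outside an event whose probability tends to $0$, the following hold:
\begin{itemize}
\item each $w_nE_k$ lies within $\delta$ of a point $w_n\g_k(e)$, with $e\in\partial J$;
\item each $w_n^{-1}N^\pm$ lies within $\delta$ of a point $w_n^{-1}\g^\pm(e)$, with $e\in\partial I$;
\item the parameter interval of $w_nN$ in the row of $w_n\g^+$ contains all points more than $\kappa/2$ from the ends of $I$.
\end{itemize}
The ten points named here lie in the supports of the measures $\eta_e$. They equidistribute on average to these measures, and $\eta_e(C)=0$. So for small $\delta$, the mean probability that one of them is within $2\delta$ of $C$ is eventually less than $q(U)\,\mP(\Omega_+)/2$.

By Step~1, there is therefore $w\in G$ such that the lifts of the paths $wE_k$ and $w^{-1}N^\pm$ lie in $F(\G)$. Moreover, $wN$ follows the row of $\g_0$ closely through its three meetings with the $E_k$.

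\smallskip
\emph{Step 3: the contradiction.} We now work with the lifts. Apply Lemma~\ref{lem-saddle} with $A=E_1\cup E_2\cup E_3$, $B=N^+\cup N^-$ and $R=F(\G)^c$. It gives $w(N)\cdot E_2=0$.

On the other hand, $w(N)$ misses $N^\pm$, since $N\subset R$. Let $c_k\in E_k$ be the three meeting points with the row of $\g_0$. Choose points $v^\pm\in N^\pm$, and a point $v$ on $w(N)$ between its passages near $c_1$ and $c_2$. Join $v^\pm$ to each $c_k$ along $N^\pm$ and $E_k$. Join $v$ to each $c_k$ along $w(N)$, ending with a very short geodesic. This is a drawing of $K_{3,3}$, which we perturb into general position.

By (1), (3) and the choice of $U$, non-adjacent edges are disjoint, with one exception. The edge from $v$ to $c_3$ may cross the two halves of $E_2$. The number of these crossings is $w(N)\cdot E_2$ modulo $2$, and it is odd by van Kampen's theorem. This contradiction proves Proposition~\ref{prop-II}.
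\endproof

This completes the proof of Theorem~\ref{thm-disjoint}, and with it the proofs of Theorems~\ref{thm-top} and \ref{thm-main}.

\end{document}
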